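\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tB}{\widetilde B}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Navier-Stokes equations in dimension two]{Derivation of the
two-dimensional incompressible Navier-Stokes equations from a
stochastic lattice gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a planar lattice gas with random, momentum-preserving
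collisions, at fixed density and with fixed rates. We prove that, on a
torus of side $n$ and in the time-scale $n^2/\sqrt{\log n}$, velocity
fields of size $\sqrt{\log n}/n$ follow the incompressible
Navier-Stokes equations. The viscosity is explicit and depends neither
on the microscopic diffusivity nor on the collision rate.
\end{abstract}

\maketitle

\section{Introduction}

Slow flows in a gas whose interactions conserve mass and momentum are
expected to obey the incompressible Navier-Stokes equations. For hard
spheres, this has been obtained in the limit of vanishing density,
through the Boltzmann equation \cite{dhm}. At fixed density, the known
derivations concern stochastic dynamics.

The basic result is due to Esposito, Marra and Yau \cite{emy}. In their
model, particles live on a discrete torus of side $n$ and carry
velocities from a finite set. A particle with velocity $v$ performs a
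random walk with drift $v$, subject to an exclusion rule, and particles
at the same site collide. In dimension $3$, for a suitable set of
velocities, a velocity field of size $1/n$ evolves in the time-scale
$n^2$ according to the Navier-Stokes equations, with a viscosity given
by the Green-Kubo formula. Quastel and Yau \cite{qy} extended the
result to weak solutions.

In dimension $2$ there are two obstructions. Thermal fluctuations are
themselves of order $1/n$, and the Green-Kubo integral diverges. The
viscosity was predicted in \cite{wag,fns} to grow as the square root of
the logarithm of the scale. For the lattice gas, Landim, Ram\'\i rez
and Yau \cite{lry} proved a lower bound of order $\log\log t$, in the
sense of Laplace transforms.

The incompressible limits known in dimension $2$ avoid these
obstructions by letting the asymmetry of the jumps vanish as
$n\to\infty$. This is the case in Beltr\'an and Landim \cite{bl}, in
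van Meurs, Tsunoda and Xu \cite{mtx}, and in the article which
motivated the present one, by Jara, Landim and Tsunoda \cite{jlt}. The
latter derives a viscous Burgers equation for asymmetries much smaller
than $(\log n)^{-1/2}$. In all these regimes the viscosity is the one
of the symmetric part of the dynamics.

Here we keep the dynamics fixed. We use the jump rates of \cite{emy},
without the exclusion rule, at an arbitrary density $\rho$, and we
normalize the velocities to have unit covariance. We prove that a
velocity field $n^{-1}\sqrt{\log n}\;u(x/n)$ evolves, in the time-scale
$n^2/\sqrt{\log n}$, according to
\begin{equation}\label{ns}
\partial_tu+(u\cdot\nabla)u+\nabla\mf p\;=\;\gamma_0\,\Delta u\;,
\qquad\nabla\cdot u\;=\;0\;,
\end{equation}
where
\begin{equation}\label{gamma}
\gamma_0^2\;=\;\frac{1+y}{8\pi\rho}\;,\qquad
y\;=\;\frac1{1+\sqrt{1+3\sqrt2}}\;\cdot
\end{equation}
To our knowledge, this is the first derivation of the planar
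Navier-Stokes equations from a particle system with fixed density and
rates, and the first proof of the exact asymptotics of the viscosity of
such a system.

The constant has the following origin. The gas is compressible, and
carries shear waves and sound waves. Let $d_0(s)|k|^2$ and
$d_1(s)|k|^2$ be their damping rates at wave number $|k|=e^{-s}$. As in
mode-coupling theory \cite{ehl}, a wave is damped by splitting into two
shorter ones, of wave number $|p|$. A shear wave can split into shear
waves whenever $|p|\gg|k|$. If sound is involved, the frequencies match
only when $|p|^2\gg|k|$. This leads formally to
\begin{equation}\label{flow}
\begin{aligned}
d_0(s)\;&=\;\frac1{16\pi\rho}\Big\{\int_0^s\frac{dr}{d_0(r)}
+\frac12\int_0^{s/2}\frac{dr}{d_1(r)}\Big\}\;,\\
d_1(s)\;&=\;\frac3{32\pi\rho}\Big\{\int_0^{s/2}\frac{dr}{d_0(r)}
+\frac12\int_0^{s/2}\frac{dr}{d_1(r)}\Big\}\;.
\end{aligned}
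\end{equation}
This system is solved by $d_j=\gamma_j\sqrt s$, with
$\gamma_1=\gamma_0/(2\sqrt2\,y)$. For a strictly incompressible fluid,
the setting of \cite{fns}, one would find $y=0$. Thus sound is absent
from the limit equation but changes its viscosity.

The proof uses Yau's relative entropy method \cite{y91}, with
correctors added to the reference state as in \cite{emy,qy}. The
correctors solve a resolvent equation truncated in the degree, as in
Landim and Yau \cite{ly}. Two further ingredients are needed. We
localize the correctors in frequency by a Combes-Thomas argument
\cite{ct}, with weights built from the partial sums of the wave
vectors. We then prove two inequalities which stand for \eqref{flow}
and require no a priori estimate of the viscosity.

These inequalities are in the spirit of the alternating resolvent
bounds of \cite{lqsy,y04,lry}. Among related results, we mention the
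sharp $(\log t)^{2/3}$ law and the Gaussian equilibrium fluctuations
obtained by Cannizzaro, Moulard and Toninelli \cite{cmt} for the planar
stochastic Burgers equation, and by Moulard \cite{m} for the planar
asymmetric exclusion process. These works also rest on a
scale-dependent diffusivity. They treat one conservation law, and the
limit is linear.

\section{Notation and results}

\subsection{Model}
Let $M$ be a probability measure on $\R^2$ with finite support $\mc V$.
We assume that
\begin{itemize}
\item[(H1)] $M$ is invariant under $v\mapsto-v$, and its moments of
order $2$ and $4$ are those of the standard Gaussian law;
\item[(H2)] if $f:\mc V\to\R$ and $f(v)+f(w)$ depends only on $v+w$,
then $f$ is affine.
\end{itemize}
For example, the coordinates of $v$ may be independent, with values
$-\sqrt3,0,\sqrt3$ and probabilities $1/6,2/3,1/6$. These are the nine
velocities of lattice Boltzmann schemes; a similar gas is simulated in
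\cite{bw}.

Let $\T^2_n=(\Z/n\Z)^2$ and $\T^2=(\R/\Z)^2$. A configuration $\eta$
gives the number $\eta(x,v)$ of particles at $x\in\T^2_n$ with velocity
$v\in\mc V$. For a list $\mb v$ of one or two velocities, let
$\delta_{x,\mb v}$ be the configuration made of particles at $x$ with
these velocities. Set $\eta_x^{[v]}=\eta(x,v)$ and
$\eta_x^{[v,w]}=\eta(x,v)\{\eta(x,w)-\mb 1_{v=w}\}$. For
$\mb v\in\mc V^2$, let $P(\mb v,\cdot)$ be the law $M\otimes M$
conditioned on having the same sum as $\mb v$. Fix $\beta>0$ and
$\kappa\ge\max_{v,j}|v_j|/2$. The generator is
\begin{align*}
LF(\eta)\;&=\;\sum_{x,v}\sum_{|e|=1}\eta(x,v)
\Big(\kappa+\frac{e\cdot v}2\Big)
\{F(\eta-\delta_{x,v}+\delta_{x+e,v})-F(\eta)\}\\
&+\;\frac\beta2\sum_x\sum_{\mb v,\mb v'\in\mc V^2}
\eta_x^{[\mb v]}P(\mb v,\mb v')
\{F(\eta-\delta_{x,\mb v}+\delta_{x,\mb v'})-F(\eta)\}\;.
\end{align*}

We write $\mu(F)$ for the integral of $F$ with respect to $\mu$. Fix
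$\rho>0$, and let $\nu$ be the product of the Poisson laws with means
$\rho M(v)$. With $\rho_{\mb v}=\prod_i\rho M(v_i)$,
\begin{equation}\label{mecke}
\nu\big(\eta_x^{[\mb v]}F(\eta)\big)\;=\;
\rho_{\mb v}\,\nu\big(F(\eta+\delta_{x,\mb v})\big)\;.
\end{equation}
It follows that $\nu$ is invariant, and that the adjoint $L^*$ in
$L^2(\nu)$ is obtained by changing the sign of $e\cdot v$.

Wave vectors belong to $(2\pi/n)\Z^2$ modulo $2\pi\Z^2$, and $|k|$ is
the distance from $k$ to $2\pi\Z^2$. For $f:\mc V\to\mathbb C$, let
\begin{equation*}
Y(k,f)\;=\;\frac1{n\sqrt\rho}\sum_{x,v}e^{-ik\cdot x}f(v)\,
\{\eta(x,v)-\rho M(v)\}\;.
\end{equation*}
Put $\tilde k=(\sin k_1,\sin k_2)$ and, for small $k\ne0$,
$\hat k=\tilde k/|\tilde k|$. The shear wave and the two sound waves
correspond to
\begin{equation*}
\phi_0(k)\;=\;\hat k^\perp\cdot v\;,\qquad
\phi_{\pm1}(k)\;=\;(1\pm\hat k\cdot v)/\sqrt2\;.
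\end{equation*}

\subsection{Main results}
Let
\begin{equation*}
\epsilon_n\;=\;\frac{\sqrt{\log n}}n\;,\qquad
\tau_n\;=\;\frac{n^2}{\sqrt{\log n}}\;\cdot
\end{equation*}
Fix a smooth, mean-zero, divergence-free field $u_0:\T^2\to\R^2$. Let
$u_t$ be the global smooth solution of \eqref{ns}, \eqref{gamma} which
starts from $u_0$. Denote by $\nu^n_t$ the product of the Poisson laws
with means $\rho M(v)\exp\{\epsilon_n\,u_t(x/n)\cdot v\}$, and by
$H(\cdot|\cdot)$ the relative entropy. The entropy between two such
measures with distinct profiles is of order $\log n$.

\begin{theorem}\label{main}
Let $\mu^n$ be probability measures such that
\begin{equation*}
H(\mu^n|\nu^n_0)\;=\;o(\log n)\;,\qquad
\Vert d\mu^n/d\nu\Vert_{L^2(\nu)}\;\le\;n^{C_0}
\end{equation*}
for some finite $C_0$. Let $\mu_t=\mu^ne^{t\tau_nL}$. Then, for every
$T>0$,
\begin{equation*}
\sup_{0\le t\le T}H(\mu_t|\nu^n_t)\;=\;o(\log n)\;.
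\end{equation*}
\end{theorem}

Both hypotheses hold for $\mu^n=\nu^n_0$.

\begin{corollary}\label{cor}
Under the same hypotheses, for every $t\ge0$ and every continuous
$G:\T^2\to\R^2$,
\begin{equation*}
\lim_{n\to\infty}\mu_t\Big(\,\Big|\frac1{\rho n^2\epsilon_n}
\sum_{x,v}G(x/n)\cdot v\;\eta(x,v)-\int_{\T^2}G\cdot u_t\,\Big|\,\Big)
\;=\;0\;.
\end{equation*}
\end{corollary}

The next result gives the damping of the three waves in equilibrium.
Let $\eta(t)$ be the process generated by $L$, and
$\gamma_{\pm1}=\gamma_0/(2\sqrt2\,y)$.

\begin{theorem}\label{equil}
Fix $\xi\in\Z^2\setminus\{0\}$, $\sigma\in\{0,\pm1\}$ and $t\ge0$. With
$k=2\pi\xi/n$ and $Y=Y(k,\phi_\sigma(k))$,
\begin{equation*}
\lim_{n\to\infty}e^{-i\sigma|\tilde k|t\tau_n}\;
\mathbb E_\nu\big[\,\overline{Y(\eta(t\tau_n))}\;Y(\eta(0))\,\big]
\;=\;e^{-4\pi^2\gamma_\sigma|\xi|^2t}\;.
\end{equation*}
\end{theorem}

\begin{remark}
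No smallness is required of $\rho$, $\beta$, $u_0$ or the asymmetry.
The absence of exclusion, on the other hand, is used throughout,
through the Fock space structure of $L^2(\nu)$. We do not treat the
model of \cite{emy,lry} with exclusion, nor initial data which carry
macroscopic sound waves.
\end{remark}

In Section \ref{s3} we state two propositions on corrected waves and
bound the entropy production. In Section \ref{s4} we deduce the main
results. The first proposition is proved in Section \ref{s5}, and the
second one, which identifies the viscosity, in Section \ref{s6}.

\section{Entropy production}\label{s3}

Constants $c,C>0$ may change from line to line. They depend only on the
model and, in Section \ref{s4}, on $u_0$, $T$, $C_0$. Inner products
are antilinear in the first entry, and $\Vert\cdot\Vert$ is the norm of
$L^2(\nu)$.

\subsection{Chaos expansion}
Let $V=L^2(M;\mathbb C)$. We call \emph{slow} the elements of the space
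$V_s$ of affine functions, and \emph{fast} those of $V_f=V_s^\perp$.
For $\phi\in V_s$, write
$(\tilde k\cdot v)\phi=\Omega_k\phi+J_k\phi$, with
$\Omega_k\phi\in V_s$ and $J_k\phi\in V_f$. By (H1), $J_k1=0$,
$\Omega_k\phi_\sigma(k)=\sigma|\tilde k|\phi_\sigma(k)$, and
\begin{equation}\label{J}
J_k\phi_0(k)=|\tilde k|\,(\hat k\cdot v)(\hat k^\perp\cdot v)\;,\qquad
J_k\phi_{\pm1}(k)=\pm|\tilde k|\,\frac{(\hat k\cdot v)^2-1}{\sqrt2}\;\cdot
\end{equation}

The Wiener-It\^o expansion \cite[Chapter 18]{lp} identifies $L^2(\nu)$
with the symmetric Fock space over $\ell^2(\T^2_n;V)$. The annihilation
operator at $x$ is
$(a_xF)(v)=\sqrt\rho\,\{F(\eta+\delta_{x,v})-F(\eta)\}$. Let $a^*(q,f)$
be the creation operator of $n^{-1}e^{-iq\cdot x}f$, so that
$Y(q,f)=a^*(q,f)1$.

A function of degree $m$ is represented by a symmetric kernel
$F(q_1,\dots,q_m)\in V^{\otimes m}$, with $\Vert F\Vert^2=\sum|F|^2$.
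We refer to its $m$ arguments as \emph{legs}; each leg has a slow and a
fast component. A function has \emph{wave vector} $k$ if its kernels
are supported on $\sum_iq_i=k$. A \emph{partial sum} is a vector
$q_I=\sum_{i\in I}q_i$, where $I$ is a non-empty proper subset of the
legs. Let $\chi_q$ be the multiplication of kernels by the indicator
that some partial sum equals $q$.

A \emph{field} is a family $h=(h_x)_{x\in\T^2_n}$ of polynomials in
$\eta$, with values in a fixed finite-dimensional space, and
$\Vert h\Vert^2=\sum_x\Vert h_x\Vert^2$. After a Fourier transform in
$x$, we count this variable as one more leg, the \emph{marked} one. The
previous definitions then apply to fields. If $h$ has a wave vector,
then $\Vert h_x\Vert=\Vert h\Vert/n$ for all $x$.

Define the fields $(\nabla F)_x=(\sqrt\kappa\,(a_{x+e_j}-a_x)F)_{j=1,2}$ and
\begin{equation*}
(BF)_x\;=\;\rho\sqrt{\beta/2}\;(1-P)\big[\mb v\mapsto
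F(\eta+\delta_{x,\mb v})\big]\;\in\;V\otimes V\;,
\end{equation*}
and let $\D=(\nabla,B)$. As $P$ is an orthogonal projection,
\eqref{mecke} shows that the collision part of $L$ is $-B^*B$. The
jumps are independent, and act on each leg separately. Therefore,
\begin{equation*}
-L^*\;=\;E+B^*B-iA\;=\;\D^*\D-iA\;.
\end{equation*}
Here $E=\nabla^*\nabla$ multiplies kernels by $\sum_i\mf e(q_i)$, with
$\mf e(q)=2\kappa\sum_j(1-\cos q_j)\asymp|q|^2$, and $A$ multiplies
them by $\sum_i\tilde q_i\cdot v_i$. Moreover, $B=B_1+B_2$, where
\begin{gather*}
(B_1F)_x=b_1\,a_xF\;,\qquad (B_2F)_x=b_2\,(a_x\otimes a_x)F\;,\\
b_1f=\sqrt{\beta\rho/2}\,(1-P)(f\otimes1+1\otimes f)\;,\qquad
b_2=\sqrt{\beta/2}\,(1-P)\;.
\end{gather*}
The operators $\nabla$ and $B_1$ mark one leg and preserve the list of
wave vectors, whereas $B_2$ merges two legs into the marked one:
\begin{equation}\label{B2}
(B_2F)(q;q_3,\dots,q_m)\;=\;\frac{\sqrt{m(m-1)}}n
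\sum_{p+p'=q}b_2F(p,p',q_3,\dots,q_m)\;.
\end{equation}

\subsection{Corrected waves}
To a small wave vector $k\ne0$ we attach the scales
\begin{equation}\label{scales}
s=s_k=\log\frac1{|k|}\;,\quad N=\lfloor s^{0.35}\rfloor\;,\quad
W=W_k=s^{0.45}\;,\quad r_j=|k|\,e^{jW}\;.
\end{equation}
Note that $N\log s\ll W\ll\sqrt s$. A quantity is \emph{negligible} if
it is $O(s^{-j})$ for every $j$, uniformly in $n$. A field $h$ is
\emph{admissible} if it has wave vector $k$, at most $N+1$ legs, and
$\Vert h\Vert\le s|k|$. It is \emph{spread} if, in addition,
$\Vert\chi_qh\Vert\le e^{-W/5}|k|$ for every $q$.

For $\omega\in\R$, let $\mathbb A_\pm=\D^*\D\mp i(A+\omega)$, so that
$\mathbb A_+=-L^*-i\omega$. Put $v_0=1$; then $v_0,v_1,v_2$ is an
orthonormal basis of $V_s$.

\begin{proposition}\label{p1}
Let $s_k$ be large and $|\omega|\le2|k|$. There exist operators $D_\pm$
on $V_s$ and, for $\phi\in V_s$, functions
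$\mc Y_\pm=\mc Y_\pm(k,\omega,\phi)$ and fields $h_\pm$, linear in
$\phi$, such that
\begin{equation}\label{fd}
\mathbb A_\pm\mc Y_\pm\;=\;
Y\big(k,[D_\pm\mp i(\Omega_k+\omega)]\phi\big)\;\mp\;iQ^<(k,\phi)
\;+\;\D^*h_\pm\;,
\end{equation}
where
\begin{equation*}
Q^<(k,\phi)\;=\;\frac1{2n\sqrt\rho}\sum_p\vartheta_k(p)\sum_{j,l=0}^2
\la v_jv_l,J_k\phi\ra\,a^*(p,v_j)\,a^*(k-p,v_l)1\;.
\end{equation*}
The cutoff satisfies $\vartheta_k(p)=1$ for $|p|<r_1$, and
$0\le\vartheta_k(p)\le C\min\{1,(r_3/|p|)^{1/2}\}$. There is also a
complex quadratic form $\mf d=\mf d(k,\omega,\phi)$ such that, for
$|\phi|=1$:
\begin{itemize}
\item[(a)] $\mc Y_\pm$ has wave vector $k$ and degree at most $N$, its
partial sums have length at least $r_1$, and
$\Vert\mc Y_\pm-Y(k,\phi)\Vert\le e^{-W/2}$.
\item[(b)] $\D\mc Y_\pm$ and $h_\pm$ are spread, and
$\Vert h_\pm\Vert/|k|$ is negligible.
\item[(c)] $\Vert D_\pm\Vert+|\mf d|\le Cs|k|^2$ and
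$\Re\mf d\ge c|k|^2$. Both $\la\phi,D_+\phi\ra$ and
$\overline{\la\phi,D_-\phi\ra}$ are equal to
$\mf d+O(s^{-c})\Re\mf d$, and
$\Vert\D\mc Y_\pm\Vert^2\le(1+s^{-c})\Re\mf d$.
\item[(d)] $|\partial_\omega\mf d|\le e^{-W}$, the number
$\mf d(k,0,\phi_0(k))$ is real, $D_\pm\phi_0(k)$ is orthogonal to $1$,
and $\overline{\mc Y_+(k,0,\phi)}=\mc Y_+(-k,0,\bar\phi)$.
\end{itemize}
\end{proposition}

The bound on the cutoff yields
\begin{equation}\label{Qlow}
\Vert E^{-1/2}Q^<(k,\phi)\Vert^2\;\le\;C\,W_k\,|k|^2|\phi|^2\;.
\end{equation}
The damping coefficients are defined by
\begin{equation*}
d_\sigma(k)\;=\;|k|^{-2}\,
\mf d\big(k,-\sigma|\tilde k|,\phi_\sigma(k)\big)\;.
\end{equation*}

\begin{proposition}\label{p2}
For $\sigma=0,\pm1$, $d_\sigma(k)/\sqrt{s_k}\to\gamma_\sigma$ as
$|k|\to0$, uniformly in $n$.
\end{proposition}

\subsection{The derivative of the entropy}
Let $\mf r$, $\mf r^*$ be the transition rates of $L$, $L^*$, and let
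$f_t=d\mu_t/d\nu$. For a function $\Phi$, set
\begin{align*}
\Gamma_2(\Phi)&=\frac12\sum_{\eta'}\mf r^*(\eta,\eta')\,
|\Phi(\eta')-\Phi(\eta)|^2\;,\\
\Gamma_3(\Phi)&=\sum_{\eta'}(\mf r+\mf r^*)(\eta,\eta')\,
|\Phi(\eta')-\Phi(\eta)|^3\;.
\end{align*}

\begin{lemma}\label{ent}
Under the hypotheses of Theorem \ref{main},
\begin{equation}\label{apriori}
H(\mu_t|\nu)+\tau_n\int_0^t\Vert\D\sqrt{f_r}\Vert^2dr\;\le\;2C_0\log n\;.
\end{equation}
For every real polynomial $\Phi_t$ with coefficients of class $C^1$,
the following inequality holds in integrated form:
\begin{equation*}
\frac d{dt}\big\{H(\mu_t|\nu)-\mu_t(\Phi_t)\big\}\le
\mu_t\Big(\tau_n\big\{L^*\Phi_t+\Gamma_2(\Phi_t)+C\Gamma_3(\Phi_t)\big\}
-\partial_t\Phi_t\Big)\;.
\end{equation*}
\end{lemma}

\begin{proof}
The sets of configurations with a given number of particles are finite
and invariant. We compute on each of them and sum. With
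$f=f_t(\eta)$ and $f'=f_t(\eta')$,
\begin{equation*}
\frac d{dt}H(\mu_t|\nu)=-\tau_n\sum_{\eta,\eta'}\nu(\eta)\,
\mf r(\eta,\eta')\,\big\{f\log(f/f')-f+f'\big\}\;.
\end{equation*}
The expression in braces is at least $(\sqrt f-\sqrt{f'})^2$. Since
$H(\mu^n|\nu)\le\log\Vert f_0\Vert^2$, this gives \eqref{apriori}. It
is also at least $fz-f'(e^z-1)$ for every real $z$. Choose
$z=\Phi_t(\eta)-\Phi_t(\eta')$ if this number lies in $[-1,1]$, and
$z=0$ otherwise. Expanding the exponential, we bound the derivative by
$\tau_n\mu_t(L\Phi_t+L^*\Phi_t+\Gamma_2+C\Gamma_3)$. It remains to
subtract the derivative of $\mu_t(\Phi_t)$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{equil} and Corollary
\ref{cor}}\label{s4}

In this section, $s=\log n$ and $N$, $W$ are the corresponding scales.
Proposition \ref{p1} is applied to $k=2\pi\xi/n$,
$0<|\xi|\le s^{1/4}$, for which $s-C\log s\le s_k\le s$. Admissible and
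spread fields refer to these wave vectors. All bounds are uniform in
$t\le T$.

We use the product formula for Poisson chaoses. Let $a_z$, $z=(x,v)$,
be the normalized annihilation operators, and let
$G=\sum_{\mb z}G(\mb z)\,a^*_{z_1}\cdots a^*_{z_m}1$, with symmetric
coefficients. Multiplication by $G$ is obtained by replacing each
$a_z^*$ with $a^*_z+a_z+\rho_v^{-1/2}a^*_za_z$ and moving the creation
operators to the left, as one checks on exponential vectors. Hence
$\la F,GF'\ra$ is a sum of $3^m$ terms
\begin{equation}\label{prod}
\sum_{\mb z,\mb z',\mb z''}G(\mb z,\mb z',\mb z'')\,c(\mb z'')\,
\la a_{\mb z}a_{\mb z''}F,\;a_{\mb z'}a_{\mb z''}F'\ra\;,
\qquad|c(\mb z'')|\le C^m\;.
\end{equation}
Let $\alpha(\mb z'')=\sum_{\mb z}\Vert a_{\mb z}a_{\mb z''}F\Vert^2$,
and define $\alpha'$ similarly from $F'$. By Schwarz inequality,
\eqref{prod} is bounded by
\begin{equation}\label{prod2}
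C^m\,\Vert G\Vert\,
\Big\{\sum_{\mb z''}\alpha(\mb z'')\,\alpha'(\mb z'')\Big\}^{1/2}\;.
\end{equation}

\begin{lemma}\label{mom}
If $G$ has degree at most $m$, $m\ge1$, then
$\Vert G\Vert_{L^{2p}(\nu)}\le(Cpm)^m\Vert G\Vert$ for all integers
$p\ge1$, and $\mu_t(|G|^4)^{1/4}\le(Csm)^m\Vert G\Vert$.
\end{lemma}

\begin{proof}
If $F$, $F'$ have degree at most $j$, then \eqref{prod2} gives
$|\la F,GF'\ra|\le(Cj)^m\Vert G\Vert\Vert F\Vert\Vert F'\Vert$. Apply
this to the successive powers of $G$ to get the first claim. Since
$\Vert f_t\Vert\le n^{C_0}$ and $\nu(f_t)=1$, interpolation bounds the
norm of $f_t$ in $L^{s/(s-1)}(\nu)$ by $e^{2C_0}$. The second claim
follows by H\"older's inequality.
\end{proof}

For $m\le CN$, the factor $(Csm)^m$ is $e^{o(W)}$. For scalar fields
$h$, $h'$, let
\begin{equation*}
\Xi_{\mb v}(h,h')\;=\;\sum_x\eta_x^{[\mb v]}\,
(\bar h_xh'_x)(\eta-\delta_{x,\mb v})\;.
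\end{equation*}

\begin{lemma}\label{conc}
If $h$, $h'$ are admissible, then
\begin{equation*}
\mu_t\Big(\big|\,\Xi_{\mb v}(h,h')-\rho_{\mb v}\sum_x\bar h_xh'_x\,\big|\Big)
\;\le\;e^{-cW}n^{-2}\;.
\end{equation*}
If they are spread, the same bound holds for
$\sum_x\bar h_xh'_x-\la h,h'\ra$.
\end{lemma}

\begin{proof}
By Lemma \ref{mom}, it suffices to bound the norms in $L^2(\nu)$. We
test against a polynomial $G$ of norm one and degree at most $CN$.

By \eqref{mecke}, the first difference gives
$\rho_{\mb v}\sum_x\nu(\{G(\eta+\delta_{x,\mb v})-G(\eta)\}\bar h_xh'_x)$.
We have $\sum_x\Vert G(\cdot+\delta_{x,\mb v})-G\Vert^2\le CN^2$ and,
by Lemma \ref{mom}, $\Vert\bar h_xh'_x\Vert\le e^{o(W)}n^{-4}$. The sum
is thus at most $e^{o(W)}n^{-3}$.

For the second difference we may take $G$ of pure degree $m\ge1$, and
apply \eqref{prod} to $\sum_x\la h_x,Gh'_x\ra$. Suppose that the list
$\mb z''$ is not empty. The function $\alpha$ is translation invariant,
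so that $\max\alpha\le n^{-2}\sum\alpha$, and \eqref{prod2} is at most
$e^{o(W)}n^{-3}$.

If $\mb z''$ is empty, one of the other two lists, say $\mb z$, is not.
Write the sums in the Fourier basis. The product
$\la a_{\mb z}h,a_{\mb z'}h'\ra$ vanishes unless the total wave vector
$q$ of $\mb z$ takes a value determined by $\mb z'$. The sum of
$\Vert a_{\mb z}h\Vert^2$ over the lists with total $q$ is at most
$N^m\Vert\chi_qh\Vert^2$. By Schwarz inequality, the term is bounded by
$e^{o(W)}\max_q\Vert\chi_qh\Vert\,\Vert h'\Vert\le e^{-cW}n^{-2}$.
\end{proof}

\begin{lemma}\label{div}
For every admissible field $h$,
\begin{equation*}
\tau_n\int_0^T|\mu_t(\D^*h)|\,dt\;\le\;Cs^{1/4}
\Big\{1+n^2\sup_{t\le T}\mu_t\Big(\sum_x|h_x|^2\Big)\Big\}^{1/2}\;.
\end{equation*}
\end{lemma}

\begin{proof}
We have $\mu_t(\D^*h)=\la\D f_t,h\ra$. Each component of $\D f_t$ is a
combination of differences $f-f'$ along transitions, and
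$|f-f'|\le|\sqrt f-\sqrt{f'}|\sqrt{2(f+f')}$. By Schwarz inequality and
\eqref{mecke},
\begin{equation*}
|\mu_t(\D^*h)|^2\;\le\;C\,\Vert\D\sqrt{f_t}\Vert^2
\sum\mu_t\big(\Xi_{\mb v}(h^\circ,h^\circ)\big)\;.
\end{equation*}
The finite sum runs over the lists $\mb v$ and the scalar components
$h^\circ$ of $h$ and of $x\mapsto h_{x-e_j}$. Now use Lemma \ref{conc},
\eqref{apriori} and $s\tau_n=n^2\sqrt s$.
\end{proof}

For $\zeta\in\Z^2$, let $Y_\zeta=(Y(2\pi\zeta/n,v_j))_{j=0,1,2}$.

\begin{lemma}\label{low}
Let $\nu'$ be $\nu$ or $\nu^n_t$. For $1\le R\le n^{1/10}$,
\begin{equation*}
\mu_t\Big(\sum_{|\zeta|\le R}|Y_\zeta-\nu'(Y_\zeta)|^2\Big)\;\le\;
C\,\{H(\mu_t|\nu')+R^2\}\;.
\end{equation*}
\end{lemma}

\begin{proof}
The sum is $|Z|^2$, for a real vector $Z$ of dimension $J\le CR^2$. For
a unit vector $b$, $b\cdot Z$ is a centered linear combination of
independent Poisson variables. Its coefficients are $O(R/n)$ and the
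sum of their squares is bounded. Hence
$\nu'(b\cdot Z>z)\le e^{-cz^2}$ for $z\le\sqrt n$. A $1/2$-net of the
sphere gives $\nu'(|Z|>z)\le5^Je^{-cz^2}$ in the same range. Thus
$\nu'(\exp\{c\min(|Z|^2,n)\})\le C5^J$, and the entropy inequality
bounds $\mu_t(\min(|Z|^2,n))$ as claimed. The remainder is at most
$\mu_t(|Z|^4)/n\le s^CR^4/n$, by Lemma \ref{mom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $u_t(\theta)=\sum_\xi\hat u_t(\xi)e^{-2\pi i\xi\cdot\theta}$. With
$k=2\pi\xi/n$ and $\mc Y_k=\mc Y_+(k,0,\phi_0(k))$, let
\begin{equation*}
\Phi_t=\sum_{0<|\xi|\le s^{1/4}}c_\xi(t)\,\mc Y_k\;,\qquad
c_\xi(t)=\sqrt{\rho s}\;\hat u_t(\xi)\cdot\hat k^\perp\;.
\end{equation*}
This function is real, by Proposition \ref{p1}(d), and
$|c_\xi|+|c'_\xi|\le C_j\sqrt s\,|\xi|^{-j}$ for all $j$. As $u$ is
smooth and divergence-free, the truncation and the projection on
$\hat k^\perp$ change $u$ and its derivatives by negligible amounts.
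Let $K=s^{1/3}$, and define the empirical velocity
\begin{equation*}
U(\theta)=\frac1{\sqrt{\rho s}}\sum_{|\zeta|\le K}
\big(Y(2\pi\zeta/n,v_j)\big)_{j=1,2}\;e^{2\pi i\zeta\cdot\theta}\;.
\end{equation*}
Denote by $(\cdot,\cdot)$ and $|\cdot|_2$ the inner product and the norm
of $L^2(\T^2)$, and put $H_n(t)=H(\mu_t|\nu^n_t)$. By Lemma \ref{low}
and \eqref{apriori},
\begin{equation}\label{U}
\mu_t(|U|_2^2)\le C\;,\qquad
s\,\mu_t(|U-u_t|_2^2)\le CH_n(t)+o(s)\;.
\end{equation}

By Proposition \ref{p1}(a) and Lemma \ref{mom}, up to errors $o(s)$ in
$L^1(\mu_t)$, the functions $\Phi_t$, $\partial_t\Phi_t$ and
$\log(d\nu^n_t/d\nu)$ are equal to $\rho s(u_t,U)$,
$\rho s(\partial_tu_t,U)$ and $\rho s\{(u_t,U)-|u_t|_2^2/2\}$. In
particular,
\begin{equation}\label{Hn}
H_n(t)\;=\;H(\mu_t|\nu)-\mu_t(\Phi_t)+\frac{\rho s}2|u_t|_2^2+o(s)\;.
\end{equation}
We now estimate the terms of Lemma \ref{ent}.

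\smallskip\noindent\emph{Step 1: $\Gamma_2$ and $\Gamma_3$.}
Consider a transition which removes $\delta_{x,\mb v}$. The increment
of $\Phi_t$ is a fixed combination of components of $\D\Phi_t$, at $x$
or $x-e_j$, evaluated at $\eta-\delta_{x,\mb v}$. So $\Gamma_2(\Phi_t)$
is a combination of at most $s^C$ functions $\Xi_{\mb v}(h,h')$, with
spread fields and coefficients $O(s)$. By Lemma \ref{conc}, it may be
replaced by its mean under $\nu$, which is
$\sum_\xi|c_\xi|^2\Vert\D\mc Y_k\Vert^2$. By Propositions \ref{p1}(c)
and \ref{p2},
\begin{equation}\label{G2}
\tau_n\,\mu_t(\Gamma_2(\Phi_t))\;\le\;
\rho s\,\gamma_0\,|\nabla u_t|_2^2+o(s)\;.
\end{equation}
Each increment, multiplied by $\eta_x^{[\mb v]}$, is a polynomial of
degree at most $N+2$ and norm at most $n^{-2}e^{o(W)}$. Lemma \ref{mom}
gives $\tau_n\mu_t(\Gamma_3(\Phi_t))\le n^{-2}e^{o(W)}$.

\smallskip\noindent\emph{Step 2: the linear part of $L^*\Phi_t$.}
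Write $F\simeq F'$ if $\sup_{t\le T}|\int_0^t\mu_r(F-F')\,dr|=o(s)$.
Collisions conserve mass, so that
$LY(k,1)=-\mf e(k)Y(k,1)-iY(k,\tilde k\cdot v)$. An integration by
parts in time shows that, for $0<|\xi|\le K$ and $b\in C^1([0,T])$,
\begin{equation}\label{mass}
\Big|\int_0^tb(r)\,\mu_r\big(Y(k,\hat k\cdot v)\big)\,dr\Big|\;\le\;
s^Cn^{-1}\Vert b\Vert_{C^1}\;.
\end{equation}
Hence $s(\nabla\psi_t,U)\simeq0$ for every smooth $\psi$. By \eqref{fd},
\begin{equation*}
L^*\mc Y_k\;=\;-Y(k,D_+\phi_0)+iQ^<(k,\phi_0)-\D^*h_+\;.
\end{equation*}
The function $D_+\phi_0$ is a combination of $\hat k\cdot v$ and
$\phi_0$. The first component is disposed of by \eqref{mass}. The
coefficient of the second is $(1+o(1))\gamma_0\sqrt s\,|k|^2$. In view
of \eqref{U}, the contribution of these terms to $\tau_nL^*\Phi_t$ is
$\simeq\rho s\gamma_0(\Delta u_t,U)$.

By Lemma \ref{conc} and Proposition \ref{p1}(b),
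$n^2\mu_t(\sum_x|h_{+,x}|^2)$ is negligible. By Lemma \ref{div}, the
terms $\D^*h_+$ contribute $O(s^{3/4})$.

\smallskip\noindent\emph{Step 3: the quadratic part.}
Write $Q^<=Q'+Q''$, where $Q'$ collects the terms whose two legs have
length at most $2\pi K/n$. Then $Q''=\nabla^*h$, with
$h=\nabla E^{-1}Q''$ admissible. By Parseval's identity in $x$,
\begin{equation*}
\sum_x|h_x|^2\;\le\;C|k|^2\sum_{K/2\le|\zeta|\le n}
\min\Big\{1,\frac{e^{4W}}{|\zeta|}\Big\}\frac{|Y_\zeta|^2}{|\zeta|^2}\;\cdot
\end{equation*}
Apply Lemma \ref{low}, with $\nu'=\nu$, on dyadic shells up to
$n^{1/10}$, and Lemma \ref{mom} beyond. The expectation of the last sum
is at most $C(s/K^2+W)\le CW$. By Lemma \ref{div}, the terms $Q''$
contribute $O(s^{3/4}\sqrt W)=o(s)$.

In $Q'$ the cutoff equals $1$. For $p+p'=k\ne0$,
\begin{equation*}
a^*(p,\phi)a^*(p',\phi')1\;=\;Y(p,\phi)Y(p',\phi')
-\frac{Y(k,\phi\phi')}{n\sqrt\rho}\;,
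\end{equation*}
and the last term may be neglected. By \eqref{J} and (H1), $Q'$ thus
becomes
$(n\sqrt\rho)^{-1}\sum_pY(p,\tilde k\cdot v)\,Y(k-p,\hat k^\perp\cdot v)$,
with the same restriction on the legs. Multiplying by $i\tau_nc_\xi$
and summing over $\xi$, we conclude that
\begin{equation}\label{drift}
\tau_nL^*\Phi_t\;\simeq\;\rho s\,\big\{\gamma_0(\Delta u_t,U)
-\big((U\cdot\nabla)u_t,U\big)\big\}\;.
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Let $Z=U-u_t$. By \eqref{drift} and \eqref{ns},
\begin{equation*}
\tau_nL^*\Phi_t-\partial_t\Phi_t\;\simeq\;\rho s\,\Big\{
\big(\nabla[\mf p-|u_t|^2/2],U\big)-\big((Z\cdot\nabla)u_t,Z\big)\Big\}\;.
\end{equation*}
The gradient term is $\simeq0$, and the other one is controlled by
\eqref{U}. By the energy identity for \eqref{ns}, the main term of
\eqref{G2} cancels the derivative of $\rho s|u_t|_2^2/2$ in \eqref{Hn}.
Lemma \ref{ent} therefore gives
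\begin{equation*}
H_n(t)\;\le\;H_n(0)+C\int_0^tH_n(r)\,dr+o(s)\;,
\end{equation*}
and Gronwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $X$ be the empirical average minus its mean under $\nu^n_t$. This
mean converges to $\int G\cdot u_t$. For $0<b\le1$,
$\log\nu^n_t(e^{\pm bsX})\le Cb^2s$. The entropy inequality gives
$\mu_t(|X|)\le\{H_n(t)+\log2\}/(bs)+Cb$. Let $n\to\infty$, then
$b\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equil}]
Take $\omega=-\sigma|\tilde k|$. The eigenvalues of $\Omega_k$ are
$|\tilde k|$ apart, and $\Vert D_+\Vert\le Cs|k|^2$. Hence
$D_+-i(\Omega_k+\omega)$ has a unit eigenvector
$\phi=\phi_\sigma(k)+O(s|k|)$. By Propositions \ref{p1}(c) and
\ref{p2}, its eigenvalue $z$ satisfies
$\tau_nz\to4\pi^2\gamma_\sigma|\xi|^2$. By \eqref{fd} and \eqref{Qlow},
$\mathbb A_+\mc Y_+=z\mc Y_++\D^*h$, with $\Vert h\Vert^2\le CW|k|^2$.
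The function $R_r=e^{-r\mathbb A_+}\mc Y_+-e^{-rz}\mc Y_+$ therefore
satisfies
\begin{equation*}
\frac d{dr}\Vert R_r\Vert^2\;\le\;-2\Vert\D R_r\Vert^2
+2\Vert h\Vert\,\Vert\D R_r\Vert\;\le\;\Vert h\Vert^2\;.
\end{equation*}
So $\Vert R_{t\tau_n}\Vert^2=O(W/\sqrt s)$. As
$\Vert\mc Y_+-Y\Vert\to0$, the result follows.
\end{proof}

\section{The adjoint generator}\label{s5}

In this section we prove Proposition \ref{p1}. All functions and fields
have wave vector $k$, and the scales are those of \eqref{scales}.

\subsection{Elimination of the terms of degree one}
By (H2), $\mc L=b_1^*b_1$ vanishes on $V_s$ and is invertible on $V_f$.
For slow $\phi,\phi'$, the product
$\{\phi(v)+\phi(w)\}\{\phi'(v)+\phi'(w)\}$ is a function of $v+w$. Hence
\begin{equation}\label{inv}
b_2(\phi\otimes\phi'+\phi'\otimes\phi)\;=\;-\rho^{-1/2}\,b_1(\phi\phi')\;.
\end{equation}
Let $\Pi_0$ be the orthogonal projection on the image under $B_1$ of
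the functions of degree one, and let $\tB=(1-\Pi_0)B$. By \eqref{inv},
$\tB$ annihilates the functions of degree two whose legs are both slow.

For $F$ with no component of degree less than two, let $\mc SF$ be the
fast function of degree one such that $B(F+\mc SF)=\tB F$. It depends
only on the component of degree two. For $f\in V_f$, let
$Q(f)=\mc S^*Y(k,f)$. This function has degree two, its kernel is
$O(|f|/n)$, and $\Vert E^{-1/2}Q(f)\Vert^2\le Cs|f|^2$. From the
definition and from \eqref{inv},
\begin{gather}
B^*B\,Y(k,\mc L^{-1}f)\;=\;Y(k,f)-Q(f)\;,\label{Q1}\\
\big\la a^*(p,\phi)a^*(k-p,\phi')1,\,Q(f)\big\ra\;=\;
\frac{\la\phi\phi',f\ra}{n\sqrt\rho}\;,\qquad\phi,\phi'\in V_s\;.\label{Q2}
\end{gather}
On the functions of degree at least two, we set
\begin{equation*}
\mc A_\pm=E+\tB^*\tB\mp i(A+\omega)\;,\qquad
\la F,F'\ra_1=\la F,(E+\tB^*\tB)F'\ra\;.
\end{equation*}

\subsection{The merging operator}
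Denote by $B_2^{\mf m}$ the operator obtained by inserting a function
$\mf m$ of the legs in the sum \eqref{B2}. In the notation of that
formula, let $R^2=|q|^2+\sum_{i\ge3}|q_i|^2$.

\begin{lemma}\label{hardy}
If $F$ has degree $m$, then
\begin{equation}\label{h1}
\Vert B_2^{\mf m}F\Vert^2\;\le\;Cm^2\sup_{q,q_3,\dots,q_m}
\Big\{\frac1{n^2}\sum_p\frac{|\mf m|^2}{|p|^2+R^2}\Big\}\,
\Vert E^{1/2}F\Vert^2\;.
\end{equation}
If $|\mf m|\le\mb 1\{p\ne0,\,p'\ne0,\,|p|\le\Lambda R\}$ for some
$\Lambda\ge2$, then
\begin{equation}\label{h2}
\Vert B_2^{\mf m}F\Vert^2\;\le\;C(m+\log\Lambda)\,\Vert E^{1/2}F\Vert^2\;.
\end{equation}
\end{lemma}

\begin{proof}
For a positive function $w$ of the legs, Schwarz inequality gives
\begin{equation*}
\Vert B_2^{\mf m}F\Vert^2\le C\sup\Big\{\frac1{n^2}\sum_p
\frac{|\mf m|^2}w\Big\}\;m(m-1)\sum w\,|F|^2\;.
\end{equation*}
Let $\mc E\asymp|p|^2+R^2$ be the multiplier of $E$. The choice
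$w=\mc E/m^2$ yields \eqref{h1}. For \eqref{h2}, take
$w=\mc E/m^2+\mf e(p)\mf e(p')/\mc E$. By the symmetry of $F$,
$m(m-1)\sum w|F|^2\le2\Vert E^{1/2}F\Vert^2$. With
$b=\min\{|p|,|p'|\}$, we have $w\ge c(R^2/m^2+b^4/R^2)$ if $b\le R$,
and $w\ge cb^2$ otherwise. Comparing sums with integrals, the two
regions contribute $Cm$ and $C\log\Lambda$.
\end{proof}

Since $R\ge\max\{2\pi/n,|k|/\sqrt m\}$, \eqref{h1} shows that, for
degrees between $2$ and $N+1$,
\begin{equation}\label{crude}
\Vert B_2F\Vert\le Cs\,\Vert E^{1/2}F\Vert\;,\qquad
\Vert\mc N_f^{1/2}F\Vert\le C\Vert B_1F\Vert\le Cs\,\Vert F\Vert_1\;,
\end{equation}
where $\mc N_f$ counts the fast legs.

The partial sums of $(p,p',q_3,\dots,q_m)$ are those of the merged list
$(q,q_3,\dots,q_m)$, together with the $2^{m-1}$ vectors $p+q_I$ and
$p'+q_I$, $I\subset\{3,\dots,m\}$. We call the latter the \emph{extra}
sums.

\subsection{Weights}
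Let $\mc G$ be the space of functions of degrees $2,\dots,N$ whose
kernels are supported on the lists with all partial sums of length at
least $r_1$. Let $\Pi$ be the orthogonal projection on $\mc G$. Merging
preserves the constraint on partial sums. On the lists which satisfy
it, define, with $\ell=s^{2/3}$,
\begin{equation*}
Z=1+\sum_I\Big(\frac{r_3}{|q_I|}\Big)^{1/2}\;,\qquad
\mf n=\frac1\ell\,\mathrm{Leb}\Big(\bigcup_I
\big[\log|q_I|,\,\log|q_I|+\ell\,\big]\Big)\;,
\end{equation*}
where $I$ runs over the non-empty proper subsets of the legs. Note that
$0\le\mf n\le Cs^{1/3}$. For a list with $m$ legs, let
\begin{equation*}
\mf w=Z^{-\alpha}\;,\quad\alpha=s^{-0.44}\;,\qquad
\mf v=e^{\alpha'(m-\mf n)}\;,\quad\alpha'=s^{-0.34}\;.
\end{equation*}
We set $\mf w=0$ on the other lists. Both weights are almost unchanged
when a leg splits into two much longer ones, and this is the only
process which produces a logarithmic divergence in \eqref{h1}.

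\begin{lemma}\label{weights}
Let $\mf u$ be one of $\mf w^{\pm1}$, $\mf v^{\pm1}$, and let
$\delta=s^{-0.002}$. For $F\in\mc G$,
\begin{equation*}
\Vert(\mf u\tB\mf u^{-1}-\tB)F\Vert\;\le\;\delta\,\Vert F\Vert_1\;.
\end{equation*}
\end{lemma}

\begin{proof}
The weights commute with $B_1$ and $\Pi_0$. The operator is thus
$(1-\Pi_0)B_2^{\mf m}$, where $1+\mf m$ is the ratio between the
weights after and before merging. Distinct degrees $m$ have orthogonal
images, and we treat them separately.

Consider first $\mf w^{\pm1}$. If $Z'$ is the value of $Z$ after
merging, then $|\mf m|\le\alpha(Z-Z')/Z'$. Let $m\ge3$. The merged list
has at least $2^{m-2}$ partial sums, of length at most $\sqrt mR$. By
Jensen's inequality, $|\mf m|^2$ is bounded by $4\alpha^2$ times the
average of $\sqrt mR/|q_I|$ over the extra sums. Uniformly in $p_0$,
\begin{equation*}
\frac1{n^2}\sum_{p\ne p_0}\frac R{|p-p_0|\,(|p|^2+R^2)}\;\le\;C\;.
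\end{equation*}
So the constant in \eqref{h1} is at most
$C\alpha^2N^{5/2}\le Cs^{-0.005}$. If $m=2$, then $Z'=1$ and
$n^{-2}\sum_p|\mf m|^2\le Cr_3$. By \eqref{inv}, only the components
with a fast leg contribute. Schwarz inequality and \eqref{crude} bound
the squared norm by $Cr_3s^2\Vert F\Vert_1^2$.

We turn to $\mf v^{\pm1}$. If $m=2$, then $|p|/|p'|=1+O(e^{-W})$, and
merging lowers $\mf n$ by $1+O(e^{-W})$. Hence $|\mf m|\le Ce^{-W}$,
and \eqref{h1} suffices. For $m\ge3$ there are three cases.

If $|p|\ge2e^\ell NR$, the extra sums have length
$|p|(1+O(e^{-\ell}))$, at least $e^\ell$ times that of the other sums.
Merging lowers $\mf n$ by $1+O(e^{-\ell})$, and
$|\mf m|\le Ce^{-\ell}$. Again \eqref{h1} suffices.

If $|p|<2e^\ell NR$ and no extra sum is shorter than $e^{-\ell}R$, then
$\mf n$ changes by at most $4$, and $|\mf m|\le C\alpha'$. By
\eqref{h2}, the constant is at most
$C\alpha'^2(N+\ell)\le Cs^{-0.01}$.

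The remaining case concerns at most $C2^Nn^2e^{-2\ell}R^2$ values of
$p$, because the extra sums do not vanish. Here $|\mf m|\le C$, and the
constant in \eqref{h1} is at most $CN^22^Ne^{-2\ell}$.
\end{proof}

The weights commute with $E$ and $A$. By the lemma, for
$F,F'\in\mc G$,
\begin{equation}\label{pert}
|\la F,(\mf u\mc A_\pm\mf u^{-1}-\mc A_\pm)F'\ra|\;\le\;
3\delta\,\Vert F\Vert_1\Vert F'\Vert_1\;.
\end{equation}
Since $\Re\la F,\mc A_\pm F\ra=\Vert F\Vert_1^2$, the equation
$\Pi\mc A_\pm g=S$ has a unique solution $g\in\mc G$ for each
$S\in\mc G$. Testing it against $\mf u^2g$, we get
\begin{equation}\label{agmon}
\Vert\mf ug\Vert_1+\Vert\mf u\tB g\Vert\;\le\;
C\,\Vert E^{-1/2}\mf uS\Vert\;.
\end{equation}

\subsection{Proof of Proposition \ref{p1}}
Let $f=J_k\phi$ and $Q=Q(f)$, so that $|f|\le C|k|$. Define
$g_\pm,g^\circ_\pm\in\mc G$ by
\begin{equation}\label{gal}
\Pi\mc A_\pm g_\pm=\mf w^2Q\;,\qquad\Pi\mc A_\pm g^\circ_\pm=\mf wQ\;.
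\end{equation}
Each of these functions satisfies $\Vert g\Vert_1\le C\sqrt s\,|k|$
and, as $E\ge cr_1^2$ on $\mc G$,
\begin{equation}\label{L2}
\Vert g\Vert\;\le\;C\sqrt s\,e^{-W}\;.
\end{equation}
On lists with $N$ legs, $\mf v\ge c\exp(s^{0.01})$. By \eqref{agmon},
for each of the four functions,
\begin{equation}\label{top}
|k|^{-1}\Vert(\tB g)_N\Vert\ \text{ is negligible,}
\end{equation}
where $(\tB g)_N$ is the component with $N$ legs. Define $\Sigma_\pm$
on $V_f$ by $Y(k,\Sigma_\pm f)=Y(k,\mc L^{-1}f)+\mc Sg_\pm$. Since
$\la Y(k,f'),\mc Sg_\pm\ra=\la Q(f'),g_\pm\ra$, we have
$\Vert\Sigma_\pm\Vert\le Cs$. Set
\begin{gather*}
\mc Y_\pm=Y(k,\phi)\pm i\{g_\pm+Y(k,\Sigma_\pm f)\}\;,\qquad
D_\pm=\mf e(k)+J_k^*\Sigma_\pm J_k\;,\\
\mf d=\mf e(k)|\phi|^2+\la f,\mc L^{-1}f\ra+\la\mf wQ,g^\circ_+\ra\;,
\qquad\vartheta_k(p)=1-\mf w(p,k-p)^2\;.
\end{gather*}
Assertion (a) follows from \eqref{L2}, and the bounds on $\vartheta_k$
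from the definition of $\mf w$.

\smallskip\noindent\emph{The identity \eqref{fd}.}
Write $\tB g_\pm=h_1+h_2$, where $h_1$ is the component with one leg.
As $B_1^*h_1=0$ and $B_1^*h_2\in\mc G$,
\begin{equation}\label{resid}
\mc A_\pm g_\pm=\mf w^2Q+R_1+R_2\;,\qquad R_j=(1-\Pi)B_2^*h_j\;.
\end{equation}
Together with \eqref{Q1} and $B(g_\pm+\mc Sg_\pm)=\tB g_\pm$, this gives
\begin{align*}
\mathbb A_\pm\{g_\pm+Y(k,\Sigma_\pm f)\}\;&=\;Y(k,f)-(1-\mf w^2)Q+R_1+R_2\\
&+\;Y\big(k,[\mf e(k)\mp i\omega\mp i\tilde k\cdot v]\Sigma_\pm f\big)\;.
\end{align*}
On the other hand,
$\mathbb A_\pm Y(k,\phi)=Y(k,[\mf e(k)\mp i(\Omega_k+\omega)]\phi)\mp iY(k,f)$.
By \eqref{Q2}, the part of $(1-\mf w^2)Q$ with two slow legs is
$Q^<(k,\phi)$. We obtain \eqref{fd} with $\pm i(R_2+R_3)$ in place of
$\D^*h_\pm$. Here $R_3$ is the sum of $R_1$, of the rest of
$-(1-\mf w^2)Q$, and of the fast part of the last term displayed above.

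These three terms have degree at most two, and each of their
components has a fast leg; for $R_1$, this is due to \eqref{inv}. Their
norms are $O(r_1\sqrt s|k|)$, $O(r_3^{1/2}|k|)$ and $O(s|k|^2)$. With
$h=B_1(B_1^*B_1)^{-1}R_3$,
\begin{equation*}
R_3\;=\;B^*h-\nabla^*\nabla E^{-1}B_2^*h\;.
\end{equation*}
By \eqref{crude}, $R_3$ is thus the image under $\D^*$ of a field of
norm at most $|k|^{5/4}$. Such a field is spread.

Next, $R_2=\nabla^*\nabla E^{-1}R_2$, and we claim that
$\Vert E^{-1/2}R_2\Vert/|k|$ is negligible. By \eqref{crude} and
\eqref{top}, we may discard the component of $h_2$ with $N$ legs. We
may also discard the lists with a leg shorter than $r_2$: on them
$\mf w^{-1}\ge\exp(s^{0.01}/2)$, while
$\Vert\mf w^{-1}h_2\Vert\le C\sqrt s|k|$ by \eqref{agmon}. On what
remains, $R\ge r_2$, and $1-\Pi$ forces an extra sum to be shorter than
$r_1$. This leaves at most $C2^Nn^2r_1^2$ values of $p$. The constant
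in \eqref{h1} is then at most $CN^22^Ne^{-2W}$, and the claim follows
by duality.

\smallskip\noindent\emph{Assertion (b).}
It remains to bound the action of $\chi=\chi_q$. This projection
commutes with $E$, $A$, $\nabla$, $B_1$, $\Pi_0$ and $\Pi$. Its
commutator with $B_2$ is $B_2^{\mf m}$, where $|\mf m|\le1$ and $\mf m$
vanishes unless an extra sum equals $q$. At most $2^N$ values of $p$
are involved, so that this commutator has norm at most $CN2^N/n$ in
$L^2$. Moreover, $\Vert\chi Q\Vert\le C|k|/n$. Test \eqref{gal} against
$\chi g_\pm$, and use \eqref{L2} and $1/n\le|k|$:
\begin{equation*}
\Vert\chi\nabla g_\pm\Vert^2+\Vert\chi\tB g_\pm\Vert^2\;\le\;
\frac{CN2^N}n\Vert g_\pm\Vert\,\big(\Vert\tB g_\pm\Vert+|k|\big)
\;\le\;e^{-2W/3}|k|^2\;.
\end{equation*}
The other terms of $\D\mc Y_\pm$ have a single leg, so this field is
spread. Finally, $E\ge cr_1^2$ on the support of $B_2^*h_2$. Hence
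\begin{equation*}
\Vert\chi E^{-1/2}R_2\Vert\;\le\;Cs\Vert\chi h_2\Vert
+\frac{CN2^N}{nr_1}\Vert h_2\Vert\;\le\;e^{-W/4}|k|\;.
\end{equation*}

\smallskip\noindent\emph{Assertion (c).}
Since $\mc A_-=\mc A_+^*$, the two numbers $\la\mf wQ,g^\circ_\pm\ra$
are conjugate, with real part $\Vert g^\circ_\pm\Vert_1^2$. This gives
the bounds on $\mf d$. The function $\tilde g_\pm=\mf w^{-1}g_\pm$
solves $\Pi\mf w^{-1}\mc A_\pm\mf w\,\tilde g_\pm=\mf wQ$. By
\eqref{pert},
$\Vert\tilde g_\pm-g^\circ_\pm\Vert_1\le C\delta\Vert g^\circ_\pm\Vert_1$
and
\begin{equation*}
\la Q,g_\pm\ra-\la\mf wQ,g^\circ_\pm\ra
=\la g^\circ_\mp,(\mc A_\pm-\mf w^{-1}\mc A_\pm\mf w)\tilde g_\pm\ra
=O(\delta)\,\Vert g^\circ_\pm\Vert_1^2\;.
\end{equation*}
This is the estimate of $\la\phi,D_\pm\phi\ra$. By orthogonality,
\begin{equation*}
\Vert\D\mc Y_\pm\Vert^2=\mf e(k)\{1+|\Sigma_\pm f|^2\}
+\la f,\mc L^{-1}f\ra+\Vert g_\pm\Vert_1^2\;.
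\end{equation*}
As $\mf w\le1$, Lemma \ref{weights} gives
$\Vert g_\pm\Vert_1\le(1+\delta)\Vert\tilde g_\pm\Vert_1$, which
completes the proof of (c).

\smallskip\noindent\emph{Assertion (d).}
The resolvent identity gives
$|\partial_\omega\mf d|\le\Vert g^\circ_-\Vert\Vert g^\circ_+\Vert$, and
we use \eqref{L2}. Next, compose the reflection $(x,v)\mapsto(-x,-v)$
with complex conjugation. This antiunitary map preserves the wave
vector of each leg, and commutes with $\mc A_+$ if $\omega=0$. It fixes
$Q(f)$ when $f$ is real and even, as is $J_k\phi_0$. Hence
$\mf d(k,0,\phi_0)$ is real. The last two statements hold because
$J_k1=0$ and because $E$, $iA$, $B$ are real operators. \qed

\section{The viscosity}\label{s6}

We prove Proposition \ref{p2}. Fix $k$, with $s=s_k$ large, and
$\sigma_0\in\{0,\pm1\}$. Let $\omega=-\sigma_0|\tilde k|$,
$f=J_k\phi_{\sigma_0}(k)/|k|$ and $Q=Q(f)$. Let $G=g_-^\circ$ be the
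corresponding solution of \eqref{gal}. Then, for a real $b\in[c,C]$,
\begin{equation}\label{dG}
d_{\sigma_0}(k)=b+\la G,\mf wQ\ra\;,\qquad
\Re\la G,\mf wQ\ra=\Vert G\Vert_1^2\le Cs\;.
\end{equation}

\subsection{Pairs of corrected waves}
Let $\varphi$ be the angle between $p$ and $k$. We say that $p$ is
\emph{regular} if
\begin{equation*}
r_4\le|p|\le e^{-s^{1/4}}\;,\qquad|p|^2/|k|\notin[s^{-20},s^{20}]\;,
\qquad\mathrm{dist}\big(\varphi,\tfrac\pi2\Z\big)\ge s^{-2}\;.
\end{equation*}
Since $s_p\ge s^{1/4}$, what is negligible or $O(s_p^{-c})$ at the
scale $s_p$ is so at the scale $s$, with another $c$. A \emph{pair} is
a set $\mb p=\{(p,\sigma),(p',\sigma')\}$, with $p$, $p'$ regular and
$p+p'=k$. The functions
$a^*(p,\phi_\sigma(p))\,a^*(p',\phi_{\sigma'}(p'))1$ are orthonormal.
We denote by $F_{\mb p}$ the corresponding coefficients of a function
$F$, and set
\begin{equation*}
\Delta_{\mb p}\;=\;\omega+\sigma|\tilde p|+\sigma'|\tilde p'|\;.
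\end{equation*}
Let $\mc P$ be the set of combinations $F$ of pairs such that
$|F_{\mb p}|\le s^2/(n|p|^2)$.

For $j=(p',\sigma')$, let $a^*_j=a^*(p',\phi_{\sigma'}(p'))$,
$p=k-p'$ and $\omega_j=\omega+\sigma'|\tilde p'|$. Note that
$|\omega_j|\le2|p|$. For $F\in\mc P$, define $\psi_j\in V_s$ by
$a_jF=Y(p,\psi_j)$, and put
$\mc C_j=\mc Y_\pm(p,\omega_j,\psi_j)-Y(p,\psi_j)$. Let
\begin{gather*}
X_\pm F=F+\sum_ja_j^*\,\mc C_j\;,\qquad
\mc QF=\sum_ja_j^*\,Q^<(p,\psi_j)\;,\\
\mc M_\pm F=\sum_ja_j^*\,Y\big(p,D_\pm(p,\omega_j)\psi_j\big)\mp i\Delta F\;.
\end{gather*}
Thus $X_\pm$ corrects each wave of a pair, at the frequency imposed by
the other one. The operator $\mc M_\pm$ changes at most one of the two
labels $\sigma$, $\sigma'$. As $\mc QF$ has degree three, \eqref{Qlow}
and Schwarz inequality give
\begin{equation}\label{QF}
|\la G,\mc QF\ra|\;\le\;C\Vert G\Vert_1
\Big\{\sum_{\mb p}W_p\,|p|^2|F_{\mb p}|^2\Big\}^{1/2}\;.
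\end{equation}

\begin{lemma}\label{pair}
For $F,F'\in\mc P$, up to negligible errors,
\begin{gather}
\Vert X_\pm F\Vert_1^2\;\le\;(1+s^{-c})\sum_j\Re\mf d(p,\omega_j,\psi_j)\;,
\label{norm}\\
\la Q,F+F'\ra=\la G,\mc M_+F-\mc M_-F'\ra-i\la G,\mc Q(F+F')\ra
+2\la G,X_-F'\ra_1\;.\label{key}
\end{gather}
\end{lemma}

\begin{proof}
The sums $\sum_j|p|^2|\psi_j|^2$ and $n^{-1}\sum_j|\psi_j|$ are at most
$s^C$. By Proposition \ref{p1}(a),
\begin{equation}\label{small}
\sum_j|p|^2\Vert\mc C_j\Vert^2\quad\text{and}\quad
\frac1n\sum_j\Vert\mc C_j\Vert\quad\text{are negligible.}
\end{equation}
Write $\mc Y_j=Y(p,\psi_j)+\mc C_j$. We have $\tB F=0$,
$[B_1,a_j^*]=0$ and $\nabla F=\sum_ja_j^*\nabla a_jF$. Therefore,
\begin{align*}
\nabla X_\pm F&=\sum_ja_j^*\nabla\mc Y_j+\sum_j[\nabla,a_j^*]\,\mc C_j\;,\\
\tB X_\pm F&=\sum_ja_j^*B\mc Y_j+(1-\Pi_0)\sum_j[B_2,a_j^*]\,\mc C_j\;.
\end{align*}
The terms $[\nabla,a_j^*]\mc C_j$ are orthogonal, with norm at most
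$C|p|\Vert\mc C_j\Vert$, and
$\Vert[B_2,a_j^*]\mc C_j\Vert\le C\sqrt N\Vert\mc C_j\Vert/n$. By
\eqref{small}, both sums of commutators are negligible.

The unmarked legs of $\D\mc Y_j$ are longer than $2|p'|$. So, for any
two indices $j$, $l$, equal or not, one of $a_l\D\mc Y_j$ and
$a_j\D\mc Y_l$ vanishes. By the commutation relations,
$\Vert\sum_ja_j^*\D\mc Y_j\Vert^2=\sum_j\Vert\D\mc Y_j\Vert^2$. Now
\eqref{norm} follows from Proposition \ref{p1}(c).

We next compute $\la G,\mc A_\pm X_\pm F\ra$. We have
\begin{equation*}
[E\mp iA,a_j^*]=\big(\mf e(p')\mp i\sigma'|\tilde p'|\big)a_j^*
\mp i\,a^*(p',J_{p'}\phi_{\sigma'})\;.
\end{equation*}
Applied to $\mc C_j$, summed over $j$ and tested against $G$, the terms
with $\mf e(p')$ and $J_{p'}$ are negligible, by Schwarz inequality,
\eqref{small} and \eqref{crude}. The operator $B$ commutes with $a_j$,
and $a_jBG=a_j\tB G$. Thus, up to a negligible error,
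\begin{equation*}
\la G,\mc A_\pm X_\pm F\ra=\sum_j\big\la a_jG,\;\mathbb A_\pm\mc Y_j
\pm i\omega_jY(p,\psi_j)\big\ra\mp i\omega\la G,F\ra\;,
\end{equation*}
where $\mathbb A_\pm$ is taken at the frequency $\omega_j$. Insert
\eqref{fd}. Since $\sum_j\Vert\D a_jG\Vert^2\le N\Vert G\Vert_1^2$, the
fields $h_\pm$ give a negligible contribution. Up to such errors,
\begin{equation}\label{AX}
\la G,\mc A_\pm X_\pm F\ra\;=\;\la G,\mc M_\pm F\mp i\mc QF\ra\;.
\end{equation}

The function $X=X_+F+X_-F'$ has degree at most $N+1$, and its partial
sums have length at least $r_4$. By the analogue of \eqref{resid} for
$G$, and by \eqref{top}, \eqref{crude}, \eqref{norm}, the difference
$\la\mc A_-G,X\ra-\la\mf wQ,X\ra$ is negligible. So is
$\la\mf wQ,X\ra-\la Q,F+F'\ra$, by \eqref{small} and because
$1-\mf w\le e^{-W/2}$ on pairs. Finally,
\begin{equation*}
\la\mc A_-G,X\ra=\la G,\mc A_+X_+F\ra-\la G,\mc A_-X_-F'\ra
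+2\la G,X_-F'\ra_1\;,
\end{equation*}
and \eqref{key} follows from \eqref{AX}.
\end{proof}

\subsection{Resonances}
A pair is \emph{resonant} if $\sigma'=-\sigma$ and either
$|p|^2>|k|$ or $\sigma=\sigma_0=0$. We claim that
\begin{equation}\label{res}
|\Delta_{\mb p}|\le|p|^2/s\ \text{ if $\mb p$ is resonant}\;,\qquad
|\Delta_{\mb p}|\ge s^{10}|p|^2\ \text{ otherwise}\;.
\end{equation}
If $\sigma'\ne-\sigma$, then $|\Delta_{\mb p}|\ge c|p|$. If
$\sigma'=\sigma=\sigma_0=0$, then $\Delta_{\mb p}=0$. In the other
cases, $\Delta_{\mb p}/|k|$ equals $\sigma\cos\varphi-\sigma_0$ up to a
negligible error, so that $cs^{-4}|k|\le|\Delta_{\mb p}|\le3|k|$. The
claim follows from the definition of regularity.

Let $R$ be a combination of non-resonant pairs, with
$|R_{\mb p}|\le Cs^2/n$. Apply \eqref{key} to $F=iR/\Delta$ and $F'=0$.
Then $|F_{\mb p}|\le Cs^{-8}/(n|p|^2)$, and the coefficients of
$\mc M_+F-R$ are $O(s^{-7}/n)$. With \eqref{dG} and \eqref{QF}, this
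gives
\begin{equation}\label{nonres}
|\la G,R\ra|\;\le\;Cs^{-6}\;.
\end{equation}

From now on, sums over $\mb p$ run over the resonant pairs. For these,
let
\begin{equation*}
m_{\mb p}=|p|^2d_\sigma(p)+|p'|^2d_{-\sigma}(p')\;,\qquad
m^0_{\mb p}=\gamma_\sigma\big(|p|^2\sqrt{s_p}+|p'|^2\sqrt{s_{p'}}\big)\;.
\end{equation*}
Let $m^\pm_{\mb p}$ be the diagonal entries of $\mc M_\pm$. By
\eqref{res} and Proposition \ref{p1}(c), (d),
\begin{equation}\label{diag}
|m^+_{\mb p}-m_{\mb p}|+|m^-_{\mb p}-\overline{m_{\mb p}}|\;\le\;
s^{-c}\Re m_{\mb p}\;.
\end{equation}
For the same reason, if $F$ is a combination of resonant pairs, the
right-hand side of \eqref{norm} may be replaced by
$(1+s^{-c})\sum_{\mb p}|F_{\mb p}|^2\Re m_{\mb p}$. The off-diagonal
entries of $\mc M_\pm$ are $O(s|p|^2)$, and they send resonant pairs to
non-resonant ones.

\begin{lemma}\label{total}
We have
$\sum_{\mb p}|Q_{\mb p}|^2/m^0_{\mb p}=(1+O(s^{-c}))\,\gamma_{\sigma_0}\sqrt s$.
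\end{lemma}

\begin{proof}
We compute $n\sqrt\rho\,|Q_{\mb p}|$, up to negligible errors, from
\eqref{Q2}, \eqref{J} and (H1). If $\sigma_0=0$, it equals
$|\sin2\varphi|$ for $\sigma=0$, and $|\sin2\varphi|/2$ for
$\sigma=\pm1$. If $\sigma_0\ne0$, these values become
$\sqrt2\sin^2\varphi$ and $\cos^2\varphi/\sqrt2$. Average the squares
over $\varphi$ and add the contributions of $\sigma=\pm1$. We get
$1/2$ and $1/4$ in the first case, $3/4$ and $3/8$ in the second.

Each pair is counted twice in a sum over $(p,\sigma)$. Since
$n|p|\ge e^{4W}$, sums may be replaced by integrals. The expression to
be computed is thus $(8\pi\rho)^{-1}$ times the sum of the previous
averages, each multiplied by $\int dr/(\gamma_\sigma\sqrt r)$. The
variable $r=s_p$ runs from $s^{1/4}$ to $s-4W$ if $\sigma=\sigma_0=0$,
and to $s/2-10\log s$ otherwise. The statement reduces to
\begin{equation*}
8\pi\rho\,\gamma_0=\frac1{\gamma_0}+\frac{\sqrt2}{4\gamma_1}\;,\qquad
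8\pi\rho\,\gamma_1=\frac{3\sqrt2}{4\gamma_0}+\frac{3\sqrt2}{8\gamma_1}\;\cdot
\end{equation*}
With $\gamma_1=\gamma_0/(2\sqrt2\,y)$, these equations read
$8\pi\rho\gamma_0^2=1+y$ and $3\sqrt2\,y^2+2y=1$. Both hold by
\eqref{gamma}.
\end{proof}

\subsection{Two inequalities}
Let $z_\sigma(p)=d_\sigma(p)/(\gamma_\sigma\sqrt{s_p})$. On the
half-plane $\Re z>0$, consider the convex functions
\begin{equation*}
\Theta_1(z)=\max\Big\{1,\frac{|z|^2}{\Re z}\Big\}\;,\qquad
\Theta_2(z)=\max\Big\{1,\frac1{\Re z}\Big\}\;.
\end{equation*}
The ratio $z_{\mb p}=m_{\mb p}/m^0_{\mb p}$ is a convex combination of
$z_\sigma(p)$ and $z_{-\sigma}(p')$, with weights close to $1/2$. Choose
a resonant pair with probability proportional to
$|Q_{\mb p}|^2/m^0_{\mb p}$, and then one of its two waves with these
weights. Denote by $\lambda_{k,\sigma_0}$ the law of the resulting wave
$(p,\sigma)$.

\begin{lemma}\label{two}
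For $\{j,l\}=\{1,2\}$,
\begin{equation*}
\Theta_j\big(z_{\sigma_0}(k)\big)\;\le\;(1+s^{-c})
\int\Theta_l\big(z_\sigma(p)\big)\,d\lambda_{k,\sigma_0}\;.
\end{equation*}
\end{lemma}

\begin{proof}
Write $d=d_{\sigma_0}(k)$, and recall that $\Re d=b+\Vert G\Vert_1^2$.

We start with $j=1$. Let $Q^{\rm res}$ be the projection of $Q$ on the
resonant pairs. We claim that
\begin{equation*}
|\la G,\mf wQ-Q^{\rm res}\ra|\;\le\;C\sqrt W\,\Vert G\Vert_1+Cs^{-6}\;.
\end{equation*}
Indeed, the sum of $n^{-2}(|p|^2+|k|^2)^{-1}$ over the irregular $p$ is
at most $CW$. On regular wave vectors $1-\mf w$ is negligible, and the
part of $Q$ with a fast leg has norm at most $Ce^{-s^{1/4}}$, so that
\eqref{crude} applies to it. The non-resonant pairs are covered by
\eqref{nonres}.

Apply \eqref{key} to the combinations of resonant pairs given by
$F=-F'=Q/(m^++m^-)$. The terms which contain $F+F'$ vanish, and
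\eqref{nonres} applies to $\mc M_+F-\mc M_-F'-Q^{\rm res}$. By
\eqref{norm} and \eqref{diag},
\begin{equation*}
|\la G,Q^{\rm res}\ra|\le(1+s^{-c})\Vert G\Vert_1\sqrt{I_1}+Cs^{-6}\;,
\qquad I_1=\sum_{\mb p}\frac{|Q_{\mb p}|^2}{m^0_{\mb p}}\,
\Theta_2(z_{\mb p})\;.
\end{equation*}
Hence $|d|\le\sqrt{\Re d}\,\{(1+s^{-c})\sqrt{I_1}+C\sqrt W\}$. By Lemma
\ref{total}, $W\le Cs^{-0.05}I_1$, so that
$|d|^2/\Re d\le(1+s^{-c})I_1$. The case $j=1$ follows from Lemma
\ref{total} and the convexity of $\Theta_2$.

For $j=2$, define on the resonant pairs
\begin{equation*}
F^0=\frac Q{m^0\,\Theta_1(z)}\;,\qquad
F=\frac{m^-F^0}{m^++m^-}\;,\qquad F'=\frac{m^+F^0}{m^++m^-}\;\cdot
\end{equation*}
Their coefficients are $O(s/(n|p|^2))$, and $F+F'=F^0$. The function
$\mc M_+F-\mc M_-F'$ has no resonant component, and \eqref{nonres}
applies to it. Let
\begin{equation*}
I_2=\la Q,F^0\ra=\sum_{\mb p}\frac{|Q_{\mb p}|^2}
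{m^0_{\mb p}\,\Theta_1(z_{\mb p})}\;\cdot
\end{equation*}
By \eqref{norm} and \eqref{diag}, up to a negligible error,
\begin{equation*}
4\Vert X_-F'\Vert_1^2\le(1+s^{-c})\sum_{\mb p}|F^0_{\mb p}|^2
\frac{|m_{\mb p}|^2}{\Re m_{\mb p}}\le(1+s^{-c})\,I_2\;.
\end{equation*}
Since $W_p/\sqrt{s_p}\le s^{-c}$, \eqref{QF} gives
$|\la G,\mc QF^0\ra|\le s^{-c}\Vert G\Vert_1\sqrt{I_2}$. By \eqref{key},
$I_2\le(1+s^{-c})\Vert G\Vert_1\sqrt{I_2}+Cs^{-6}$. As $\Re d\ge c$, it
follows that $I_2\le(1+s^{-c})\Re d$. We conclude by Lemma \ref{total},
the inequality between the harmonic and the arithmetic means, and the
convexity of $\Theta_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Let $\Theta=\max\{\Theta_1,\Theta_2\}$, and fix $s_*$ large. Let $S(t)$
be the supremum of $\Theta(z_\sigma(k))$ over all $n$, $\sigma$ and $k$
with $s_*\le s_k\le t$. It is finite by Proposition \ref{p1}(c). By the
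proof of Lemma \ref{total}, $\lambda_{k,\sigma_0}$ gives mass at least
$1/2$ to $\{s_p\le s_k/2\}$. For large $t$, Lemma \ref{two} thus yields
\begin{equation*}
S(t)\;\le\;(1+Ct^{-c})\,\frac{S(t)+S(t/2)}2\;,
\end{equation*}
and hence $S(t)\le(1+Ct^{-c})S(t/2)$. Iterating, we see that $S$ is
bounded.

Let $S_\infty$ be the upper limit of $\Theta(z_\sigma(k))$ as
$s_k\to\infty$, over all $n$ and $\sigma$. Suppose that $S_\infty>1$.
Take $j$ and a sequence of waves $(k,\sigma_0)$ along which
$\Theta_j\to S_\infty$, and let $l=3-j$. On the support of
$\lambda_{k,\sigma_0}$, $\Theta_l\le S_\infty+o(1)$. By Lemma
\ref{two}, $\Theta_l\to S_\infty$ in $\lambda_{k,\sigma_0}$-probability.
The shear waves with $s/4\le s_p\le s/3$ have mass at least $c$. We may
therefore choose among them a sequence with
$\Theta_l(z_0(p))\to S_\infty$. By the same argument,
$\Theta_j\to S_\infty$ in $\lambda_{p,0}$-probability.

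Consider now the shear waves $(q,0)$ with $s/8\le s_q\le s/5$. Outside
sectors of total angle $O(s^{-2})$, both $\lambda_{k,\sigma_0}$ and
$\lambda_{p,0}$ give each of them mass at least $c/(sn^2|q|^2)$. These
masses add up to at least a positive constant. Hence there is such a
wave with $\Theta_1(z_0(q))>1$ and $\Theta_2(z_0(q))>1$. This is
impossible, because $z_0(q)$ is real by Proposition \ref{p1}(d).

Therefore $S_\infty=1$. In other words, $\liminf\Re z_\sigma(k)\ge1$
and $\limsup|z_\sigma(k)|^2/\Re z_\sigma(k)\le1$. These two bounds
imply that $z_\sigma(k)\to1$.
\end{proof}

\end{document}
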